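\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\rH}{\mathrm{H}}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}

\begin{document}

\title{Uniform model-mixing and positive entropy throughout a weak equivalence class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract} Suppose that $G$ is a non-abelian free group, or more generally a countable sofic group which is acylindrically hyperbolic. We construct a free mixing $G$-action such that every action weakly equivalent to it has infinite sofic entropy along every sofic approximation, and hence infinite Rokhlin entropy. This gives a negative answer to the question of Ab\'ert and Bowen whether zero entropy is generic in each weak equivalence class. The proof combines the uniform model-mixing of Austin and Burton with a rigidity property of a process built from an error-correcting code. \end{abstract}

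\section{Introduction}

Let $G$ be a countably infinite group, and consider its measure-preserving actions on standard probability spaces. Following Kechris \cite{K}, one action is weakly contained in another if every finite piece of its statistics can be approximately reproduced inside the other. Two actions are weakly equivalent if each is weakly contained in the other; see \cite{BK20} for a survey. If $G$ is amenable then all free ergodic actions are weakly equivalent, so the class of such an action says nothing about its entropy. Non-amenable groups can have many more classes. For these groups the role of Kolmogorov--Sinai entropy is played by sofic entropy \cite{Bow10,KeLi11,Ke13} and by Rokhlin entropy \cite{Sew19}. The Rokhlin entropy of an ergodic action is the infimum of the Shannon entropies of its generating partitions, and it is an upper bound for sofic entropy.

In \cite{Bow16}, Bowen proved that the generic action of any countably infinite group has zero Rokhlin entropy. He also proved that the same holds inside the weak equivalence class of the Bernoulli shifts. Following a suggestion of Ab\'ert, he posed the problem of whether zero Rokhlin entropy is generic in \emph{every} weak equivalence class. To our knowledge no class was known in which this fails. We show that a class of free actions may contain no action of zero entropy, and even no action of finite entropy.

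By a $G$-process we mean a shift-invariant probability measure $\mu$ on $A^G$, where the state space $A$ is finite. We write $\mu^m$ and $\mu^{\bN}$ for its Cartesian powers, with the diagonal action.

\begin{theorem} \label{thm:main} Let $G$ be a countable sofic group which is acylindrically hyperbolic. There is a free mixing $G$-process $(A^G,\mu)$ such that the following hold for every sofic approximation $\Sigma$ to $G$.
\begin{enumerate}[label=(\roman*)]
\item Sofic entropy along $\Sigma$ is bounded below by a positive constant on the weak equivalence class of $\mu$.
\item Every action weakly equivalent to $\mu^{\bN}$ has infinite sofic entropy along $\Sigma$.
\end{enumerate}
The same two statements hold for Rokhlin entropy. \end{theorem}

This applies to all countable non-abelian free groups, to fundamental groups of closed hyperbolic surfaces, and to all residually finite non-elementary hyperbolic groups. In particular, such a group has a free mixing action which is not weakly equivalent to any action with a finite generating partition.

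Our starting point is the work of Austin and Burton \cite{AB16}. They consider probability measures on the model spaces of a process which are nearly independent over well-separated sets of vertices, and call this property uniform model-mixing. By restricting to a separated set of positive density, they show that every nontrivial local observable pushes such measures forward to measures of linear entropy. It follows that every nontrivial factor has positive sofic entropy. Their bound deteriorates as the window of the observable grows, and weak containment produces observables with arbitrarily large windows. However, a version of their argument needs only the mutual information between the observable and one \emph{fixed} window. We therefore look for a process such that every approximate copy of it inside its own powers shares much information with a fixed window. We call such a process anchored. This notion and a strong form of uniform model-mixing are defined in Section \ref{sec:defs}. In the next statement, $\preceq$ denotes weak containment.

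\begin{theorem} \label{thm:criterion} Let $\Sigma$ be a sofic approximation to a countably infinite group $G$. Let $(A^G,\mu)$ be a weakly mixing, anchored $G$-process which has a strongly model-mixing sequence of measures over $\Sigma$. Then there is $c>0$ such that for every $m \in \bN$ and every $G$-action $(Z,\zeta)$,
\[ \mu^m \preceq \zeta \preceq \mu^{\bN} \qquad \Longrightarrow \qquad \mathrm{h}_\Sigma(Z,\zeta) \geq cm. \] \end{theorem}

As in \cite{AB16}, we obtain examples by coinduction. If $F \leq G$ and $\nu$ is an $F$-process, then $\mathrm{CInd}_F^G(\nu)$ is the $G$-process which places independent copies of $\nu$ on the right cosets of $F$. The subgroup in \cite{AB16} is cyclic, whereas ours is free of large rank. Call a torsion-free subgroup $F \leq G$ \textbf{nearly malnormal} if there is a finite subgroup $N \leq G$, commuting elementwise with $F$, such that $F \cap g^{-1}Fg$ is trivial for every $g \notin FN$.

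\begin{theorem} \label{thm:construction} Let $G$ be a countable sofic group with a nearly malnormal free subgroup $F$ of rank $512$. There is an $F$-process $\nu$ such that $\mathrm{CInd}_F^G(\nu)$ is free, mixing and anchored, and has a strongly model-mixing sequence of measures over every sofic approximation to $G$. \end{theorem}

Several ideas in the proof of Theorem \ref{thm:construction} come from elsewhere. The process $\nu$ is a randomly twisted Tanner code \cite{Tan81}, and our use of the spectral gap follows the distance estimate of Sipser and Spielman \cite{SS96}. The closest earlier construction is that of Austin, Bowen and Shriver \cite{ABS}. They used parity-check codes to obtain processes of completely positive entropy whose model spaces, along random sofic approximations, break into small and distant clusters. Playing a continuous deformation against a gap is the method of Gamarnik and Sudan \cite{GS17}, and in another setting that of Popa \cite{Pop08}. The counting in Lemma \ref{lem:dual} is in the spirit of the zero-pattern method \cite{RBG01}. Rigidity under weak containment was previously found for profinite and distal actions \cite{AE12,IT16}.

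We do not know whether Theorem \ref{thm:main} extends to all non-amenable sofic groups. Our proof that the process is anchored uses both the Cayley tree of $F$ and near malnormality.

\section{Preliminaries}

\subsection{Notation}

We keep to the conventions of \cite{AB16}. The group acts on $A^G$ by $(g\cdot a)(h) = a(hg)$. For $W \subseteq G$, the projection to $A^W$ is $\pi_W$ and the corresponding marginal of $\mu$ is $\mu_W$. For finite $M$ we regard $\mu^M$ as a process with state space $A^M$.

An observable on an action $(Z,\zeta)$ is a measurable map $\phi$ from $Z$ to a finite set $B$. It defines an equivariant map $\phi^G:Z \to B^G$ by $\phi^G(z)(g) = \phi(g\cdot z)$. An observable on $A^G$ is local if it factors through $\pi_W$ for some finite $W$. Spaces of measures carry the weak$^*$ topology. The action $(Z,\zeta)$ is \textbf{weakly contained} in $(Z',\zeta')$, written $\zeta \preceq \zeta'$, if for every observable $\beta:Z \to B$ and every neighborhood $\mathcal{O}$ of $\beta^G_*\zeta$ there is an observable $\phi:Z' \to B$ with $\phi^G_*\zeta' \in \mathcal{O}$.

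A sofic approximation is a sequence of maps $\Sigma = (\sigma_n:G \to \mathrm{Sym}(V_n))$, with each $V_n$ finite, having the following property. For fixed $g,h \in G$, all but $o(|V_n|)$ points $v$ satisfy $\sigma_n^g\sigma_n^h\cdot v = \sigma_n^{gh}\cdot v$, and also $\sigma_n^g\cdot v \neq v$ if $g \neq 1$. Write $\sigma_n^W(v) = \{\sigma_n^g\cdot v: g \in W\}$. For $\overline{a} \in A^{V_n}$ put
\[ \Pi_v(\overline{a}) = \bigl(\overline{a}(\sigma_n^g\cdot v)\bigr)_{g \in G}, \qquad \Pi_{v,W} = \pi_W\circ\Pi_v, \qquad \phi^{\sigma_n}(\overline{a})(v) = \phi(\Pi_v(\overline{a})), \]
where $\phi$ is a local observable. The empirical distribution of $\overline{a}$ is the law of $\Pi_v(\overline{a})$ for a uniformly random $v \in V_n$. The set of configurations whose empirical distribution lies in $\mathcal{O}$ is denoted by $\Omega(\mathcal{O},\sigma_n)$.

We use Kerr's definition of sofic entropy \cite{Ke13}, written in terms of observables:
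\begin{equation} \label{eq:sofic} \mathrm{h}_\Sigma(Z,\zeta) = \sup_\xi\ \inf_{\beta,\rho}\ \inf_{\mathcal{O}}\ \limsup_{n\to\infty} \frac{1}{|V_n|}\log\bigl|\rho^{V_n}\bigl(\Omega(\mathcal{O},\sigma_n)\bigr)\bigr|. \end{equation}
Here $\xi$ is an observable on $Z$, the first infimum is over observables $\beta:Z \to B$ and maps $\rho$ on $B$ with $\xi = \rho\circ\beta$, and $\mathcal{O}$ is an open neighborhood of $\beta^G_*\zeta$. The map $\rho^{V_n}$ applies $\rho$ in each coordinate.

Shannon entropy, mutual information and Kullback--Leibler divergence are denoted by $\rH$, $\rI$ and $\rD(\cdot\,\|\,\cdot)$. Their standard properties, including the inequalities of Fano and Pinsker, can be found in \cite{CovTho06}.

\subsection{Two information theoretic estimates}

These are variants of Lemmas 2.1 and 4.1 of \cite{AB16}.

\begin{lemma} \label{lem:count} Let $B$ be a finite set, let $\nu_n$ be a probability measure on $B^{V_n}$, and suppose that $\nu_n(E_n) \to 1$. Then $\log|E_n| \geq \rH(\nu_n) - o(|V_n|)$. \end{lemma}

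\begin{proof} Conditioning on whether $E_n$ occurs gives
\[ \rH(\nu_n) \leq \log 2 + \log|E_n| + (1-\nu_n(E_n))|V_n|\log|B|. \]
Since $G$ is infinite, $|V_n| \to \infty$, and the lemma follows. \end{proof}

\begin{lemma} \label{lem:info} Let $\alpha = (\alpha_v)_{v \in J}$ and $\beta = (\beta_v)_{v \in J}$ be finite families of finite-valued random variables. Suppose the $\alpha_v$ take values in a common set, and let $p$ be a probability measure on that set. Then
\[ \rH(\beta) \geq \sum_{v \in J}\rI(\alpha_v;\beta_v) - \rD\bigl(\mathrm{law}(\alpha)\,\|\,p^J\bigr). \] \end{lemma}

\begin{proof} We have
\begin{align*} \rH(\beta) \geq \rH(\alpha) - \rH(\alpha\,|\,\beta) &\geq \rH(\alpha) - \sum_v \rH(\alpha_v\,|\,\beta_v) \\ &= \sum_v \rI(\alpha_v;\beta_v) - \Bigl(\sum_v \rH(\alpha_v) - \rH(\alpha)\Bigr). \end{align*}
The last bracket is at most the divergence in the statement, since that divergence equals the bracket plus $\sum_v \rD(\mathrm{law}(\alpha_v)\,\|\,p)$. \end{proof}

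\section{Strong model-mixing and anchored processes} \label{sec:defs}

Fix a sofic approximation $\Sigma$. For a finite set $W' \subseteq G$, call $J \subseteq V_n$ \textbf{$W'$-spread} if the sets $\sigma_n^{W'}(v)$, $v \in J$, are pairwise disjoint.

\begin{definition} \label{def:mix} Let $(A^G,\mu)$ be a $G$-process and let $\mu_n$ be a probability measure on $A^{V_n}$ for each $n$. The sequence $(\mu_n)$ is \textbf{strongly model-mixing} for $\mu$ if for every finite $W \subseteq G$ there are a nonempty finite set $W' \subseteq G$, sets $Y_n \subseteq V_n$ with $|Y_n| = (1-o(1))|V_n|$, and numbers $\epsilon_n \to 0$, such that
\[ \rD\Bigl(\bigl((\Pi_{v,W})_{v \in J}\bigr)_*\mu_n\,\Big\|\,(\mu_W)^J\Bigr) \leq \epsilon_n|J| \]
for every $W'$-spread set $J \subseteq Y_n$. We call $W'$ a \textbf{margin} for $W$. \end{definition}

Singletons are $W'$-spread. So Pinsker's inequality shows that
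\begin{equation} \label{eq:local} (\Pi_{v,W})_*\mu_n \to \mu_W \quad \mbox{uniformly over } v \in Y_n. \end{equation}

Definition \ref{def:mix} is modeled on \cite[Definition 3.1]{AB16}. The main difference is that the entropy lost per vertex tends to zero at a fixed separation. Because divergence is additive, this has the following consequence. If $(\mu_n)$ is strongly model-mixing for $\mu$, then for every finite $M$ the sequence $(\mu_n^M)$ is strongly model-mixing for $\mu^M$ \emph{with the same margins}.

This property alone cannot give Theorem \ref{thm:criterion}. Product measures form a strongly model-mixing sequence for a Bernoulli shift, and by \cite{Bow16} the weak equivalence class of a Bernoulli shift contains actions of zero entropy. The second hypothesis is as follows.

\begin{definition} \label{def:anchor} Let $(A^G,\mu)$ be a $G$-process with $\rH(\mu_{\{1\}}) > 0$. It is \textbf{anchored} if there are a finite set $W \subseteq G$ and an open neighborhood $\mathcal{U}$ of $\mu$ with the following property. For every $M \in \bN$ and every observable $\psi:(A^M)^G \to A$,
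\[ \psi^G_*\mu^M \in \mathcal{U} \qquad \Longrightarrow \qquad \rH_{\mu^M}(\psi\,|\,\pi_W) \leq \tfrac{1}{2}\rH(\mu_{\{1\}}). \] \end{definition}

The point is that $W$ depends neither on $M$ nor on $\psi$.

\section{Proof of Theorem \ref{thm:criterion}}

In the next two lemmas, $(\mu_n)$ is a strongly model-mixing sequence for a process $(A^G,\mu)$. The first is a standard observation from \cite{Aus16}.

\begin{lemma} \label{lem:empirical} Suppose that $\mu$ is ergodic. If $\phi$ is a local observable and $\mathcal{O}$ is a neighborhood of $\phi^G_*\mu$, then $\phi^{\sigma_n}_*\mu_n\bigl(\Omega(\mathcal{O},\sigma_n)\bigr) \to 1$. \end{lemma}

\begin{proof} Let $\overline{a}$ have law $\mu_n$. By (\ref{eq:local}), the expectation of its empirical distribution converges to $\mu$. Since $\Sigma$ is a sofic approximation, any subsequential limit of the law of this empirical distribution is supported on invariant measures. As $\mu$ is an extreme invariant measure, the empirical distribution converges to $\mu$ in probability. Finally, for a fixed finite $W$, the configurations $\Pi_v(\phi^{\sigma_n}(\overline{a}))$ and $\phi^G(\Pi_v(\overline{a}))$ agree on $W$ for all $v$ outside a set of size $o(|V_n|)$ which does not depend on $\overline{a}$. Since $\phi^G$ is continuous, the lemma follows. \end{proof}

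The second is the separated-set argument of \cite[Section 4]{AB16}, arranged so that the constant does not depend on the window of the observable.

\begin{lemma} \label{lem:entropy} Let $W \subseteq G$ be finite, with margin $W'$. Every local observable $\psi$ satisfies
\[ \liminf_{n\to\infty}\frac{1}{|V_n|}\rH(\psi^{\sigma_n}_*\mu_n) \geq \frac{\rI_\mu(\psi;\pi_W)}{|W'|^2}. \] \end{lemma}

\begin{proof} Choose a finite set $W_1 \supseteq W$ such that $\psi$ factors through $\pi_{W_1}$. Let $Y_n$ be the intersection of the sets which Definition \ref{def:mix} provides for $W$ and for $W_1$. Let $J_n$ be a maximal $W'$-spread subset of $Y_n$. By maximality, every $v \in Y_n$ satisfies $\sigma_n^g\cdot v = \sigma_n^{g'}\cdot v'$ for some $g,g' \in W'$ and $v' \in J_n$. Hence
\[ |J_n| \geq \frac{|Y_n|}{|W'|^2} = (1-o(1))\frac{|V_n|}{|W'|^2}. \]

For $v \in J_n$ consider the random variables $\alpha_v = \Pi_{v,W}$ and $\beta_v = \psi\circ\Pi_v$ on $(A^{V_n},\mu_n)$. Applying (\ref{eq:local}) to $W_1$ shows that $\rI(\alpha_v;\beta_v) \to \rI_\mu(\psi;\pi_W)$ uniformly over $v \in J_n$. Lemma \ref{lem:info} with $p = \mu_W$, together with Definition \ref{def:mix} for $W$, now gives
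\[ \rH(\psi^{\sigma_n}_*\mu_n) \geq \rH\bigl((\beta_v)_{v \in J_n}\bigr) \geq |J_n|\bigl(\rI_\mu(\psi;\pi_W) - o(1)\bigr). \qedhere \] \end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}] Let $W$ and $\mathcal{U}$ be as in Definition \ref{def:anchor}, and let $W'$ be a margin for $W$. Put
\[ h_0 = \rH(\mu_{\{1\}}), \qquad c = \frac{h_0}{4|W'|^2}. \]
Suppose that $\mu^m \preceq \zeta \preceq \mu^{\bN}$.

Let $\mathcal{V}$ be the set of probability measures on $(A^m)^G$ whose $m$ marginals on $A^G$ all lie in $\mathcal{U}$, and whose marginal at the identity has entropy greater than $\frac{3}{4}mh_0$. This is an open neighborhood of $\mu^m$. Since $\mu^m \preceq \zeta$, there is an observable $\xi:Z \to A^m$ with $\xi^G_*\zeta \in \mathcal{V}$. We use this $\xi$ in (\ref{eq:sofic}).

Let $\xi = \rho\circ\beta$ with $\beta:Z \to B$, and let $\mathcal{O}$ be an open neighborhood of $\beta^G_*\zeta$. After shrinking $\mathcal{O}$, we may assume that applying $\rho$ in each coordinate maps $\mathcal{O}$ into $\mathcal{V}$. Since $\zeta \preceq \mu^{\bN}$, there is a $B$-valued observable $\phi$ with $\phi^G_*\mu^{\bN} \in \mathcal{O}$. By approximating $\phi$ in measure, we may assume that it is a local observable on $(A^M)^G$ for some finite $M$.

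Write $\psi = \rho\circ\phi = (\psi_1,\dots,\psi_m)$. Then $\psi^G_*\mu^M \in \mathcal{V}$, so Definition \ref{def:anchor} applies to each $\psi_i$. Therefore
\begin{equation} \label{eq:mutual} \rI_{\mu^M}(\psi;\pi_W) \geq \rH_{\mu^M}(\psi) - \sum_{i=1}^m\rH_{\mu^M}(\psi_i\,|\,\pi_W) \geq \frac{mh_0}{4}. \end{equation}

The process $\mu^M$ is ergodic because $\mu$ is weakly mixing. The sequence $(\mu_n^M)$ is strongly model-mixing for it, and $W'$ is still a margin for $W$. By Lemma \ref{lem:empirical},
\[ \psi^{\sigma_n}_*\mu_n^M\Bigl(\rho^{V_n}\bigl(\Omega(\mathcal{O},\sigma_n)\bigr)\Bigr) \to 1. \]
Lemmas \ref{lem:count} and \ref{lem:entropy} and the bound (\ref{eq:mutual}) yield
\[ \liminf_{n\to\infty}\frac{1}{|V_n|}\log\bigl|\rho^{V_n}\bigl(\Omega(\mathcal{O},\sigma_n)\bigr)\bigr| \geq cm. \]
This holds for all $\beta$, $\rho$ and $\mathcal{O}$, so $\mathrm{h}_\Sigma(Z,\zeta) \geq cm$. \end{proof}

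\section{Proof of Theorem \ref{thm:construction}}

Let $S_+$ be a free basis of $F$ and let $S = S_+ \cup S_+^{-1}$. The Cayley tree of $F$ has edges $\{f,sf\}$ for $s \in S$, and right multiplication acts on it by automorphisms. Write $B(\ell)$ for the ball of radius $\ell$ about $1$. Set
\[ d = |S| = 1024, \qquad k = \frac{d}{4} = 256, \qquad K = 2^{24}, \qquad \eta = 10^{-5}. \]
Fix a prime $q \equiv 1 \pmod K$ so large that $(2K)^d/q \leq \eta$.

\subsection{The process}

Let $C \leq \Fq^S$ be a Reed--Solomon code of dimension $d-k$. Thus $C$ consists of the evaluations, at $d$ distinct points, of the polynomials of degree less than $d-k$. It projects bijectively onto any $d-k$ coordinates. Consequently $C^\perp$ has dimension $k$, and every nonzero element of $C^\perp$ has at least $d-k+1$ nonzero coordinates.

Let $T \leq \Fq^\times$ be the subgroup of order $K$, and let $L$ be the set of orbits of $T$ on $\Fq$. Square brackets denote passage to orbits, coordinate by coordinate. Let $\kappa$ be the law of $[x] \in L^S$ for a uniformly random $x \in C$. Under $\kappa$ all coordinates have the same law, and any $d-k$ of them are independent.

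Call $w \in [C]$ \textbf{isolated} if every other element of $[C]$ differs from $w$ in at least $k$ coordinates. Let $C^\circ \subseteq L^S$ be the set of isolated elements.

\begin{lemma} \label{lem:isolated} We have $\kappa(C^\circ) \geq 1-\eta$. \end{lemma}

\begin{proof} Suppose that $x \in C$ and $[x]$ is not isolated. Then there are $x' \in C$ with $[x'] \neq [x]$, a set $S' \subseteq S$ of size $d-k+1$, and $\tau \in T^{S'}$, such that $x'(s) = \tau_sx(s)$ for $s \in S'$. The vector $\tau$ is not constant. Indeed, if it were, then $x' - \tau x$ would be an element of $C$ vanishing on $S'$, hence zero, and so $[x'] = [x]$.

The projection of $C$ to $\Fq^{S'}$ is a hyperplane $h^\perp$, and all coordinates of $h$ are nonzero. Since $x' \in C$, we have
\[ \sum_{s \in S'}\tau_sh(s)x(s) = 0. \]
As $\tau$ is not constant, $(\tau_sh(s))_{s \in S'}$ is not a multiple of $h$. So for fixed $S'$ and $\tau$ this equation has probability $1/q$. There are at most $(2K)^d$ choices of $S'$ and $\tau$. \end{proof}

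Put $A = L^{S_+}$. We regard $a \in A^F$ as a labeling of the edges of the tree by elements of $L$, the edge $\{f,sf\}$ having label $a(f)(s)$ for $s \in S_+$. The \textbf{star} at $f$ is the element of $L^S$ whose $s$-coordinate is the label of $\{f,sf\}$. Write $\st(a)$ for the star at $1$. Then
\begin{equation} \label{eq:consistent} \st(a)(s) = \st(s\cdot a)(s^{-1}) \qquad \mbox{for all } s \in S. \end{equation}

Define $\nu$ by sampling the star at $1$ from $\kappa$ and then working outwards. The star at each new vertex is sampled from $\kappa$, conditioned on the one label that has already been chosen. The probability of a labeling of the edges meeting a finite subtree is the product of the $\kappa$-probabilities of its stars, divided by the product of the probabilities of the labels on its internal edges. This formula does not involve the root, so $\nu$ is invariant.

For $s \in S$, let $E_s$ be the set of edges in the component of $s$ after the edge $\{1,s\}$ is deleted. We call $E_sf$ the \textbf{branch} beyond $\{f,sf\}$. The construction has the following Markov property. Let $Q$ be any subtree, and condition on the labels of all edges meeting $Q$. Then the labelings of the branches beyond the edges leaving $Q$ are independent, and the law of each depends only on the label of the edge that leads to it.

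The power $\nu^M$ has the same description, with $L^M$ and $\kappa^M$ in place of $L$ and $\kappa$. By a \textbf{tree system} we mean an $F$-action of the form
\[ (X,\bP) = (A^F,\nu)^M \times (U,\upsilon)^F, \]
where $M$ is finite and $(U,\upsilon)$ is a standard probability space, possibly trivial. We write its points as $(a,u)$, where $a$ labels the edges by elements of $L^M$. Finally, put $\mu = \mathrm{CInd}_F^G(\nu)$.

\begin{lemma} \label{lem:gap} The process $\mu$ is mixing and free. Moreover, if $\Delta$ is a set of measure $\delta$ in a tree system, then
\begin{equation} \label{eq:spectral} \sum_{s \in S}\bP(\Delta \cap s^{-1}\Delta) \leq d\delta^2 + 64\delta. \end{equation} \end{lemma}

\begin{proof} If $f \in F$ has length at least $2\ell+2$, then some vertex outside $B(\ell) \cup B(\ell)f$ separates these two balls. Any two coordinates of the star at that vertex are independent. By the Markov property, the labels of the edges meeting $B(\ell)$ are therefore independent of the labels of the edges meeting $B(\ell)f$.

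It follows that a mean-zero function $\varphi \in L^2(\bP)$ depending on finitely many coordinates is orthogonal to all but finitely many of its translates. Let $\Lambda\varphi = \sum_{s \in S}\varphi\circ s$. By Kesten's theorem \cite{Kes59}, the number of walks of length $2j$ between two given vertices of the tree is at most $(2\sqrt{d-1})^{2j} \leq 64^{2j}$. Hence $\langle\Lambda^{2j}\varphi,\varphi\rangle \leq C_\varphi 64^{2j}$ for all $j$, and so the spectral measure of $\varphi$ is supported in $[-64,64]$. Such functions are dense among the mean-zero functions, so $\Lambda$ has norm at most $64$ on the latter. Applying this to $1_\Delta - \delta$ proves (\ref{eq:spectral}).

Every finite subset of $G$ lies in a set $W = B(\ell)\Theta$, where $\Theta$ is finite and its elements lie in distinct right cosets of $F$. A coset meets each of $W$ and $Wg$ in at most one ball. If it meets both, then the centers of these balls are at distance at least $2\ell+2$ unless $g \in \Theta^{-1}B(2\ell+1)\Theta$. So $\pi_W$ and $\pi_{Wg}$ are independent under $\mu$ for all but finitely many $g$, and $\mu$ is mixing.

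The measure $\nu$ is mixing and is not a point mass, so it has no atoms. If $g \in F\setminus\{1\}$, then $g$ has infinite order, and its fixed set is $\mu$-null by mixing. If $g \notin F$, then on its fixed set the two independent $\nu$-samples $(a(f))_{f \in F}$ and $(a(fg))_{f \in F}$ coincide. So this set is also null. \end{proof}

\subsection{Anchoring}

The next lemma says that a labeling with mostly isolated stars, if it is a factor of a tree system, can be read off almost entirely from a single star of that system.

\begin{lemma} \label{lem:rigid} Let $(X,\bP)$ be a tree system and let $w(a,u) = \st(a)$. Let $\psi:X \to A$ be an observable and put $y = \st\circ\psi^F$. If $\bP(y \notin C^\circ) \leq 2\eta$, then there is a function $\vartheta$ such that $\bP(\psi \neq \vartheta(w)) \leq 1/10$. \end{lemma}

\begin{proof} \emph{Step 1: deformations.} Attach to each vertex $f$ further independent random variables: a sample $u'_f$ from $\upsilon$, and uniform variables $\gamma_f$ and $z_{f,s}$ ($s \in S$) in $[0,1]$. The result is another tree system $\widetilde{X}$, whose measure we also denote by $\bP$. We define two kinds of families of maps $R_t:\widetilde{X} \to X$, indexed by $t \in [0,1]$.

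In the first kind, $R_t$ leaves $a$ unchanged and replaces $u_f$ by $u'_f$ whenever $\gamma_f < t$.

The second kind depends on a generator $s_0 \in S_+$, and leaves $u$ unchanged. For each $s \in S$, fix a measurable map $b_s$ such that, if $z$ is uniform in $[0,1]$, then $b_s(l,z)$ has the conditional law of the labeling of $E_s$ given that $\{1,s\}$ has label $l$. Call the edge $\{f,s_0f\}$ \emph{cut} if $\gamma_f < t$. Let $Q$ be the component of $1$ after the cut edges are deleted. The map $R_t$ keeps the labels of all edges meeting $Q$. For each cut edge $\{f,sf\}$ with $f \in Q$, it replaces the labeling of $E_sf$ by the translate of $b_s(l,z_{f,s})$, where $l$ is the label of that cut edge.

Each of these families has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Every $R_t$ is measure-preserving, and $R_0$ is the projection to $X$.
\item There is a set of at least $d-2$ elements $s \in S$ such that $R_t(s\cdot\widetilde{x}) = s\cdot R_t(\widetilde{x})$ for all $t$ and $\widetilde{x}$.
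\item The map $t \mapsto y\circ R_t$ is continuous in probability.
\end{enumerate}
For the first kind, (a) and (b) are clear. For the second kind, (a) follows from the Markov property after conditioning on the variables $\gamma_f$. Property (b) holds for $s \neq s_0^{\pm1}$: the vertices $1$ and $s$ then lie in the same component, and the rule depends on the root only through its component. To prove (c), suppose first that $y$ depends on finitely many coordinates. Then $y\circ R_t = y\circ R_{t'}$ unless one of finitely many variables $\gamma_f$ lies between $t$ and $t'$. The general case follows by approximating $y$ in measure and using (a).

\medskip
\emph{Step 2: a gap.} Fix one of the families, and put
\[ y_t = y\circ R_t, \qquad \Delta_t = \{y_t \neq y_0\}, \qquad \delta_t = \bP(\Delta_t). \]
By (a), outside a set of measure at most $4\eta$ both $y_0$ and $y_t$ are isolated. If $\widetilde{x} \in \Delta_t$ lies outside that set, then $y_0(\widetilde{x})$ and $y_t(\widetilde{x})$ differ in at least $k$ coordinates $s$. At least $k-2$ of these are covered by (b). For such $s$, (\ref{eq:consistent}) gives
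\[ y_t(s\cdot\widetilde{x})(s^{-1}) = y_t(\widetilde{x})(s) \neq y_0(\widetilde{x})(s) = y_0(s\cdot\widetilde{x})(s^{-1}), \]
so $s\cdot\widetilde{x} \in \Delta_t$. Integrating and applying (\ref{eq:spectral}) to $\widetilde{X}$, we obtain
\[ 254(\delta_t - 4\eta) \leq 1024\delta_t^2 + 64\delta_t. \]
If $\delta_t \leq 1/16$, then the right side is at most $128\delta_t$, and hence $\delta_t \leq 9\eta$. Thus $\delta_t$ never lies in the interval $(9\eta,1/16]$. It is continuous in $t$ by (c), and $\delta_0 = 0$. Therefore
\begin{equation} \label{eq:stable} \delta_1 \leq 9\eta. \end{equation}

\emph{Step 3: conclusion.} Let $\chi$ be the standard basis vector of $\mathbb{R}^{L^S}$ indexed by $y$. For a $\sigma$-algebra $\mathcal{F}$ on $X$ put
\[ \mathrm{V}(\mathcal{F}) = \bE\bigl\|\chi - \bE[\chi\,|\,\mathcal{F}]\bigr\|^2 = 1 - \bE\sum_{j \in L^S}\bP(y=j\,|\,\mathcal{F})^2. \]
This decreases as $\mathcal{F}$ grows. It equals the probability that two conditionally independent copies of $y$ over $\mathcal{F}$ are different.

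For the first kind of family, $y_0$ and $y_1$ are such copies over the $\sigma$-algebra $\mathcal{F}_0$ generated by $a$. So $\mathrm{V}(\mathcal{F}_0) \leq 9\eta$ by (\ref{eq:stable}).

For $s \in S$, let $\mathcal{F}_s$ be generated by $u$ and the labels of all edges outside $E_s$. Take the second kind of family with $s_0 \in \{s,s^{-1}\}$. At $t=1$ the component $Q$ is almost surely the subgroup generated by $S_+\setminus\{s_0\}$. So $y_0$ and $y_1$ are conditionally independent copies of $y$ over the $\sigma$-algebra generated by $u$ and the labels of the edges meeting $Q$. That $\sigma$-algebra is contained in $\mathcal{F}_s$, so $\mathrm{V}(\mathcal{F}_s) \leq 9\eta$.

Conditionally on $w$, the field $u$ and the labelings of the $d$ branches $E_s$ are independent. The Efron--Stein inequality \cite{ES81} bounds the variance of a function of independent variables by the sum, over the variables, of its expected conditional variance given all the others. Applying it conditionally on $w$ gives
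\[ \mathrm{V}(\sigma(w)) \leq \mathrm{V}(\mathcal{F}_0) + \sum_{s \in S}\mathrm{V}(\mathcal{F}_s) \leq 9(d+1)\eta < \frac{1}{10}. \]
A probability vector $p$ satisfies $\max_jp_j \geq \sum_jp_j^2$. Hence $y$ equals its most likely value given $w$ with probability at least $9/10$. Since $\psi$ is the restriction of $y$ to $S_+$, this proves the lemma. \end{proof}

\begin{lemma} \label{lem:anchored} The process $\mu$ is anchored. \end{lemma}

\begin{proof} Let $N$ be the finite subgroup in the definition of near malnormality. Put $W = B(1)N$, and let $\mathcal{U}$ be the set of measures on $A^G$ under which $\st(a|_F)$ is isolated with probability greater than $1-2\eta$. This set is open, and it contains $\mu$ by Lemma \ref{lem:isolated}.

We claim that the restriction of $\mu^M$ to $F$ is a tree system. For each $g \in N$, the map $a \mapsto (a(fg))_{f \in F}$ is $F$-equivariant, because $g$ commutes with $F$. The cosets $Fg$ with $g \in N$ are distinct, so together these maps give a copy of $\nu^{M|N|}$. The stabilizer in $F$ of any other right coset $Fg$ is $F \cap g^{-1}Fg$, which is trivial. Choose representatives $Fg_i$ for the $F$-orbits of these other cosets, and put
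\[ u_f = \bigl(a(f'g_if)\bigr)_{f' \in F,\,i}. \]
The cosets $Fg_if$ are all distinct. So the $u_f$ are independent and identically distributed, and they are independent of the copy of $\nu^{M|N|}$. They depend equivariantly on $a$, which proves the claim. The star $w$ of this tree system is a function of $\pi_W$.

Now suppose that $\psi^G_*\mu^M \in \mathcal{U}$. Lemma \ref{lem:rigid} and Fano's inequality give
\[ \rH_{\mu^M}(\psi\,|\,\pi_W) \leq \log 2 + \tfrac{1}{10}\log|A| \leq \log 2 + \tfrac{d}{20}\log q \leq \tfrac{d}{8}\log q. \]
On the other hand, the $d/2$ labels which make up $a(1)$ are independent under $\mu$, and each of their values has probability at most $K/q \leq q^{-1/2}$. Hence $\rH(\mu_{\{1\}}) \geq \frac{d}{4}\log q$, as required. \end{proof}

\subsection{The model measures}

Let $\Sigma$ be any sofic approximation to $G$. Let $\Gamma_n$ be the multigraph on $V_n$ with an edge $e$ from $v$ to $v' = \sigma_n^s\cdot v$ for each $v \in V_n$ and $s \in S_+$. The two half-edges of $e$ are denoted by $(v,s)$ and $(v',s^{-1})$, so the set of all half-edges is $V_n\times S$.

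Choose independent uniform elements $\lambda_e \in T$, one for each edge. For $P \subseteq V_n$, let $\mathcal{C}_\lambda(P)$ be the vector space of all $x \in C^P$ such that
\begin{equation} \label{eq:primal} x_{v'}(s^{-1}) = \lambda_ex_v(s) \end{equation}
for every edge $e$ with both ends in $P$. Given $\lambda$, choose $x$ uniformly from $\mathcal{C}_\lambda(V_n)$ and put
\[ \overline{a}(v) = \bigl([x_v(s)]\bigr)_{s \in S_+}. \]
Let $\mu_n$ be the law of $\overline{a}$, with $\lambda$ averaged out.

We must show that the equations outside a set $P$ impose few additional constraints on $x|_P$. Let $\mathcal{D}_\lambda(P)$ be the vector space of all $h \in (C^\perp)^{V_n\setminus P}$ such that
\begin{equation} \label{eq:dual} h_v(s) = -\lambda_eh_{v'}(s^{-1}) \end{equation}
for every edge $e$ with both ends outside $P$. The random twists were introduced for the sake of the next lemma, which assumes nothing about the global structure of $\Gamma_n$.

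\begin{lemma} \label{lem:dual} Suppose that each vertex outside $P$ is joined to $P$ by at most one edge. Let $v_0 \notin P$, and suppose that every non-backtracking path of length $j$ from $v_0$ visits $j+1$ distinct vertices. Then the probability that some $h \in \mathcal{D}_\lambda(P)$ has $h_{v_0} \neq 0$ is at most $2^{-j}$. \end{lemma}

\begin{proof} By the support of $h$ we mean the set of half-edges on which it is nonzero. Any space of vectors is spanned by its nonzero elements of minimal support. So if the event occurs, then it is witnessed by some $h$ whose support $\Xi$ is minimal. By minimality, the elements of $\mathcal{D}_\lambda(P)$ supported in $\Xi$ are exactly the multiples of $h$.

Let $m$ be the number of vertices at which $h$ is nonzero, and let $E(\Xi)$ be the set of edges with both half-edges in $\Xi$. By (\ref{eq:dual}), an edge with both ends outside $P$ has either both or neither of its half-edges in $\Xi$. Each of the $m$ vertices has at least $d-k+1$ half-edges in $\Xi$, and at most one of these leads to $P$. So the graph formed by $E(\Xi)$ on these vertices has minimum degree at least $d-k$. It follows that
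\[ m \geq j+1 \qquad\mbox{and}\qquad |E(\Xi)| \geq \frac{(d-k)m}{2}. \]
This graph is connected, since the restriction of $h$ to a component also lies in $\mathcal{D}_\lambda(P)$. Explore it from $v_0$ in breadth-first order, recording at each vertex which of its half-edges lie in $\Xi$. This record determines $\Xi$, so for given $m$ there are at most $2^{dm}$ possibilities for $\Xi$.

The elements of $(C^\perp)^{V_n\setminus P}$ supported in $\Xi$ form a space of dimension at most $km$. Inside this space, the equations (\ref{eq:dual}) for $e \in E(\Xi)$ cut out the line through $h$. So the same line is cut out by the equations for some $E' \subseteq E(\Xi)$ with $|E'| \leq km$. Given $\Xi$, there are at most $2^{dm}$ possibilities for $E'$.

Now fix $\Xi$ and $E'$, and condition on $(\lambda_e)_{e \in E'}$. If a witness $h$ with these data exists, then it is already determined up to a scalar. For $e \in E(\Xi)\setminus E'$ both sides of (\ref{eq:dual}) are nonzero, so the equation holds for at most one value of $\lambda_e$. The number of these edges is at least
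\[ \frac{(d-k)m}{2} - km = \frac{dm}{8}. \]
Thus the probability that a witness with the given $\Xi$ and $E'$ exists is at most $K^{-dm/8} = 8^{-dm}$. Altogether, the probability in the statement is at most
\[ \sum_{m \geq j+1}4^{dm}8^{-dm} \leq 2^{-j}. \qedhere \] \end{proof}

\begin{lemma} \label{lem:models} The sequence $(\mu_n)$ is strongly model-mixing for $\mu$. \end{lemma}

\begin{proof} Divergence decreases under projections. So it is enough to treat $W = B(\ell)\Theta$, where the elements of the nonempty finite set $\Theta$ lie in distinct right cosets of $F$. Put $W' = B(\ell+1)\Theta$.

Let $Y_n$ be the set of $v \in V_n$ such that $g \mapsto \sigma_n^g\cdot v$ is injective on $B(\ell_n)\Theta$ and
\[ \sigma_n^s\sigma_n^g\cdot v = \sigma_n^{sg}\cdot v \qquad \mbox{for all } s \in S_+ \mbox{ and } g \in B(\ell_n)\Theta. \]
If $\ell_n \to \infty$ slowly enough, then $|Y_n| = (1-o(1))|V_n|$. We take $Y_n$ empty for the finitely many $n$ with $\ell_n \leq \ell+1$. For $v \in Y_n$, the map $g \mapsto \sigma_n^g\cdot v$ embeds the forest $B(\ell_n)\Theta$ in $\Gamma_n$, and its image contains every edge at the images of the vertices in $B(\ell_n-1)\Theta$.

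Let $J \subseteq Y_n$ be $W'$-spread, and put
\[ P = \bigcup_{v \in J}\sigma_n^W(v), \qquad \partial = \bigcup_{v \in J}\sigma_n^{W'}(v)\setminus P. \]
Then $P$ induces a disjoint union of copies of the tree $B(\ell)$, indexed by $J\times\Theta$. Each vertex $v_0 \in \partial$ is joined to $P$ by exactly one edge, whose half-edge at $v_0$ we denote by $(v_0,s_{v_0})$. No other vertex outside $P$ is joined to $P$. Let $\partial_\lambda$ be the set of $v_0 \in \partial$ at which some element of $\mathcal{D}_\lambda(P)$ is nonzero. Lemma \ref{lem:dual} applies to each $v_0 \in \partial$ with $j = \ell_n-\ell-1$, so
\begin{equation} \label{eq:boundary} \bE|\partial_\lambda| \leq 2^{-(\ell_n-\ell-1)}|W'||J|. \end{equation}

We claim that the projection of $\mathcal{C}_\lambda(V_n)$ to $\mathcal{C}_\lambda(P)$ has image of codimension at most $|\partial_\lambda|$. Let $\mathcal{Z} \leq \Fq^\partial$ be the space of vectors $(x_{v_0}(s_{v_0}))_{v_0 \in \partial}$ with $x \in \mathcal{C}_\lambda(V_n\setminus P)$. An element of $\mathcal{C}_\lambda(P)$ determines, linearly through (\ref{eq:primal}), a vector of required boundary values in $\Fq^\partial$. It extends to $V_n$ if and only if this vector lies in $\mathcal{Z}$. So it suffices to show that every $p \in \mathcal{Z}^\perp$ is supported in $\partial_\lambda$.

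For such $p$, the functional $\sum_{v_0}p_{v_0}x_{v_0}(s_{v_0})$ on $C^{V_n\setminus P}$ vanishes whenever the equations (\ref{eq:primal}) outside $P$ hold. So there are scalars $p_e$, indexed by the edges with both ends outside $P$, such that
\[ \sum_{v_0 \in \partial}p_{v_0}x_{v_0}(s_{v_0}) - \sum_ep_e\bigl(x_{v'}(s^{-1}) - \lambda_ex_v(s)\bigr) = 0 \qquad \mbox{for all } x \in C^{V_n\setminus P}. \]
Let $h$ be the vector of coefficients of the left side. Then $h \in (C^\perp)^{V_n\setminus P}$, and $h_{v'}(s^{-1}) = -p_e$ and $h_v(s) = \lambda_ep_e$ for each such edge $e$. Hence $h \in \mathcal{D}_\lambda(P)$. Since $h_{v_0}(s_{v_0}) = p_{v_0}$, the claim follows.

Given $\lambda$, the restriction $x|_P$ is uniform on the image of this projection. Its divergence from the uniform measure on $\mathcal{C}_\lambda(P)$ is therefore at most $|\partial_\lambda|\log q$.

For comparison, suppose that $\lambda$ is chosen as before and then $x|_P$ is chosen uniformly from all of $\mathcal{C}_\lambda(P)$. The trees which make up $P$ are then independent. On each of them, the vector at the center is uniform in $C$, and the vector at each child is uniform in $C$ subject to the single equation (\ref{eq:primal}) linking it to its parent. After averaging over $\lambda_e \in T$, the vector at the child is uniform in $C$ subject only to having the right $T$-orbit in that coordinate. Thus the stars $[x_v]$ follow the rule which defines $\nu$. In this comparison model, the family $(\Pi_{v,W}(\overline{a}))_{v \in J}$, which is a function of $x|_P$, has law exactly $(\mu_W)^J$.

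Divergence is jointly convex and decreases under maps. Together with (\ref{eq:boundary}), this gives
\[ \rD\Bigl(\bigl((\Pi_{v,W})_{v \in J}\bigr)_*\mu_n\,\Big\|\,(\mu_W)^J\Bigr) \leq \bE|\partial_\lambda|\log q \leq \epsilon_n|J|, \]
where $\epsilon_n = 2^{-(\ell_n-\ell-1)}|W'|\log q \to 0$. \end{proof}

\begin{proof}[Proof of Theorem \ref{thm:construction}] Combine Lemmas \ref{lem:gap}, \ref{lem:anchored} and \ref{lem:models}. \end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}] By \cite[Theorem 1.2]{Osi16}, an acylindrically hyperbolic group contains a proper infinite hyperbolically embedded subgroup. We use two results of Dahmani, Guirardel and Osin. First, for every $r \in \bN$ such a group contains a hyperbolically embedded subgroup of the form $F\times N$, with $F$ free of rank $r$ and $N$ finite \cite[Theorem 6.14]{DGO17}. Second, a hyperbolically embedded subgroup has finite intersection with its conjugate by any element outside it \cite[Proposition 4.33]{DGO17}. Take $r = 512$. If $g \notin FN$, then $F \cap g^{-1}Fg$ is finite, and hence trivial. So $F$ is nearly malnormal.

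Let $\mu$ be the free mixing process given by Theorem \ref{thm:construction}. Fix $\Sigma$, and let $c > 0$ be given by Theorem \ref{thm:criterion}. If $(Z,\zeta)$ is weakly equivalent to $\mu$, then $\mu \preceq \zeta \preceq \mu^{\bN}$, so $\mathrm{h}_\Sigma(Z,\zeta) \geq c$. If it is weakly equivalent to $\mu^{\bN}$, then $\mu^m \preceq \zeta \preceq \mu^{\bN}$ for every $m$, so $\mathrm{h}_\Sigma(Z,\zeta) = \infty$. This proves (i) and (ii).

To pass to Rokhlin entropy, we check that any action with $\zeta \preceq \mu^{\bN}$ is ergodic. Suppose it had an invariant set of measure $\delta \in (0,1/2]$. Then finite powers of $\mu$ would contain sets of measure arbitrarily close to $\delta$ which are arbitrarily close to being invariant under $S$. The restrictions of these powers to $F$ are tree systems, as shown in the proof of Lemma \ref{lem:anchored}. So (\ref{eq:spectral}) would give $d\delta \leq d\delta^2 + 64\delta$, which is false. Finally, the sofic entropy of an action is at most the Shannon entropy of any generating partition \cite{Bow10,KeLi11,Ke13}. So both lower bounds also hold for Rokhlin entropy. \end{proof}

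\end{document}
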